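# A self-adjoint operator on a Krein space with no invariant subspace, and a Hilbert space operator with no invariant closed set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a bounded self-adjoint operator on a separable Krein space with no nontrivial closed invariant subspace. This gives a negative answer to the Pontryagin–Krein–Langer problem on invariant maximal nonnegative subspaces, and it disproves Phillips' conjecture on invariant extensions of dual subspaces. The same method gives an operator on a separable Hilbert space for which every nonzero vector has a dense orbit. This answers the invariant subset problem for Hilbert space in the negative. The proofs are self-contained.

## 1. Introduction

### 1.1. Invariant extensions

A basic question of extension theory is whether an extension can be chosen to keep the symmetries of the given operator. For positive operators the answer is yes. Tarcsay and Titkos [TT, Theorem 3.3 and Corollary 4.3] show that the Krein–von Neumann extension inherits intertwining relations. In a Hilbert space $\mathcal K$, their result says in particular the following. If $A$ has a bounded positive extension and $B$ is bounded with $B^*A\subset AB$, then the smallest positive extension $A_N$ satisfies $B^*A_N=A_NB$.

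The general form of the question is due to Phillips [Ph]. A *Krein space* is a Hilbert space $H$ with an operator $J=J^*=J^{-1}$ and the form $[x,y]=\langle Jx,y\rangle$. A bounded operator $T$ is *self-adjoint* on it if $JT=T^*J$. A subspace is *nonnegative* if $[x,x]\ge0$ on it. A *dual pair* consists of a nonnegative and a nonpositive subspace that are orthogonal for $[\cdot,\cdot]$.

> **Phillips' conjecture.** A dual pair that is invariant under a commutative algebra of bounded operators, closed under the Krein space adjoint, extends to an invariant dual pair of maximal semidefinite subspaces.

To see the connection, give $\mathcal K\oplus\mathcal K$ the quadratic form $2\operatorname{Re}\langle y,x\rangle$. The relation $B^*A\subset AB$ says that the graph of $A$ is invariant under the self-adjoint operator $B\oplus B^*$. The graph of $A_N$ is then an invariant maximal nonnegative subspace containing it.

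For one generator and the pair $(\{0\},\{0\})$, the conjecture contains a classical problem: *does every bounded self-adjoint operator, or every unitary operator, on a Krein space have an invariant maximal nonnegative subspace?*

The known results are affirmative under extra hypotheses:

- One eigenspace of $J$ is finite-dimensional (Pontryagin [Po]; Naimark [Na] for commuting families).
- An off-diagonal corner of the operator with respect to $J$ is compact (Langer [L1], Krein [Kr]).
- The operator is definitizable (Langer [L2]).

For further cases of Phillips' conjecture see [Ph, La, Ma]. For unbounded and dissipative versions see [Py, LT].

### 1.2. Invariant subspaces and subsets

Enflo [En] and Read [R1] constructed Banach space operators without nontrivial closed invariant subspaces. Read [R2] constructed an operator on $\ell^1$ without nontrivial closed invariant *subsets*. On Hilbert space, Grivaux and Roginskaya [GR] obtained operators with a very small set of vectors whose orbit is not dense.

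In 2026 OpenAI [OA] answered the hyperinvariant subspace problem negatively. The first Hilbert space operator without a nontrivial closed invariant subspace was then given in [Cl]. Badea [Ba] obtained quasinilpotent, quasidiagonal and real examples, and [Lp] treats reflexive $L^p$ spaces. The preprint [Cv] treats invariant closed convex sets, a problem between the subspace and subset problems.

The existence of an operator $T$ without invariant subspaces does not by itself settle either of our two problems. The usual way to make $T$ self-adjoint on a Krein space is to pass to $T\oplus T^*$, and this always leaves the maximal nonnegative subspace $\mathcal K\oplus 0$ invariant. Also, $T$ may be a contraction, in which case it leaves the unit ball invariant.

### 1.3. Results

**Theorem A.** *There are a separable complex Hilbert space $H$, an operator $J=J^*=J^{-1}$ whose two eigenspaces are infinite-dimensional, and a bounded quasinilpotent operator $T$ with $JT=T^*J$, such that the only closed $T$-invariant subspaces are $\{0\}$ and $H$.*

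**Corollary B.**

1. *Neither the self-adjoint operator $T$ nor the unitary operator $e^{iT}$ on this Krein space has a nonzero invariant semidefinite subspace. Phillips' conjecture fails for a singly generated algebra.*
2. *There are a closed densely defined symmetric operator $A$ in a Hilbert space, with deficiency indices $(\infty,\infty)$, and a bounded operator $B$ with $B^*A\subset AB$, with the following property. The only closed operators $\widetilde A$ with $A\subset\widetilde A\subset A^*$ and $B^*\widetilde A\subset\widetilde AB$ are $A$ and $A^*$. In particular, no maximal dissipative extension of $A$ keeps the relation.*

**Theorem C.** *On a separable infinite-dimensional complex Hilbert space $H$ there is a quasinilpotent operator $T$, of arbitrarily small norm, such that*
$$\{e^{qT}x:\ q=1,2,\dots\}$$
*is dense in $H$ for every $x\neq0$. Thus the only nonempty closed sets invariant under $e^T$ are $\{0\}$ and $H$.*

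The operators in Theorems A and C are different. Forgetting the complex structure gives Theorem C for real Hilbert space as well.

To our knowledge, Theorem A, Corollary B and Theorem C are new. The preprint [Cv] mentions the construction of an operator without invariant closed subsets as a separate matter. We know of no available proof, but cannot exclude simultaneous work on Theorem C. The bare existence of a Hilbert space operator without invariant subspaces is due to [Cl]. We know that paper only through later accounts, use nothing from it, and claim no priority for any ingredients it may share with ours.

### 1.4. The method

We obtain $T$ as a rapid norm limit of operators $T_n=(t_n\otimes1)\oplus0$. Here $t_n$ is similar to one nilpotent Jordan block on a finite-dimensional space $V_n$, and $t_n\otimes 1$ acts on a subspace $L^2(\Omega_n;V_n)$ of $H$.

Suitable polynomials in $T$ are almost contractive, and act on this subspace almost as multiplication by the coordinates of $\Omega_n$. Hence the compression of an invariant projection is close in norm to a matrix-valued function. The invariant subspaces of a Jordan block form a chain, and this forces the compression to be almost scalar on a copy of $V_{n-1}$.

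Each step of the construction involves an almost arbitrary matrix polynomial. One choice preserves an indefinite form and gives Theorem A. Another choice, built from a polynomial that maps the disc into a thin strip, controls a high power of $e^T$ and gives Theorem C.

Rapid successive approximation goes back to Enflo and Read. The use of multiplication operators together with fibres whose invariant subspaces form a chain is in the spirit of [OA]. The strategy of making orbit closures equal to cyclic subspaces is that of [R2, GR].

## 2. The finite-dimensional step

### 2.1. Notation

The standard basis of $\mathbb C^r$ is $e_0,\dots,e_{r-1}$. We use three matrices:

- the shift $S_r$, with $S_re_s=e_{s+1}$ for $s<r-1$ and $S_re_{r-1}=0$;
- the corner $R_r$, with $R_re_{r-1}=e_0$ and $R_re_s=0$ for $s<r-1$;
- the flip $\Phi_r$, with $\Phi_re_s=e_{r-1-s}$.

We identify $\mathbb C^r\otimes\mathbb C^N$ with $\mathbb C^{rN}$ by $e_s\otimes e_j=e_{s+rj}$.

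An operator on $\mathbb C^r$ is called *Jordan* if it is similar to $S_r$. We need two standard facts.

- A strictly lower triangular matrix whose subdiagonal entries are all nonzero is Jordan. Its invariant subspaces are exactly the tails $\mathcal T_s=\operatorname{span}\{e_j:j\ge s\}$, and it maps $\mathcal T_s$ onto $\mathcal T_{s+1}$.
- Every operator commuting with a Jordan operator is a polynomial in it.

For $d\ge2$ put
$$\lambda_a=e^{\pi i(2a+1)/d}\quad(0\le a<d),\qquad Z=\operatorname{diag}(\lambda_0,\dots,\lambda_{d-1}).$$
The numbers $\lambda_a$ are distinct, $\lambda_a^d=-1$, and $\lambda_{d-1-a}=\overline{\lambda_a}$.

**Definition 2.1.** Let $t$ be a Jordan operator on $V=\mathbb C^r$, and let $\eta>0$. A *$(d,\eta)$-refinement* of $t$ consists of an isometry $W:\mathbb C^d\to\mathbb C^N$, a Jordan operator $t'$ on $V\otimes\mathbb C^N$, and a polynomial $p$ with $p(0)=0$, subject to (R1)–(R3) below. We write
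$$\iota=1_V\otimes W,\qquad w=d^{-1/2}\,W(e_0+\dots+e_{d-1}).$$
For a self-adjoint operator $k$ on $V\otimes\mathbb C^N$ we put
$$\operatorname{osc}(k)=\max_{\|v\|=\|v'\|=1}\big|\langle k(v\otimes w),v\otimes w\rangle-\langle k(v'\otimes w),v'\otimes w\rangle\big|.$$

- **(R1)** $\|t'-\iota(t\otimes1)\iota^*\|\le\eta$.
- **(R2)** $\|p(t')\|\le1+\eta$ and $\|p(t')\iota-\iota(1\otimes Z)\|\le\eta$.
- **(R3)** If $0\le k\le1$ and $(1-k)t'k=0$, then $\operatorname{osc}(k)\le1/d$.

### 2.2. Constructing refinements

Fix $V=\mathbb C^r$, an integer $d\ge2$, and an invertible operator $g$ on $V$. For an odd positive integer $\ell$, put $N=d\ell$ and $S=S_N$, and define
$$u_a=\ell^{-1/2}\sum_{j=0}^{\ell-1}\lambda_a^{(\ell-1)/2-j}\,e_{a\ell+j}\qquad(0\le a<d).$$
These are unit vectors with disjoint supports, so $We_a=u_a$ defines an isometry. Since $\lambda_{d-1-a}=\lambda_a^{-1}$, we have
$$\Phi_NW=W\Phi_d. \tag{2.1}$$

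Each of the vectors $Su_a-\lambda_au_a$ and $S^*u_a-\overline{\lambda_a}u_a$ has at most two nonzero coordinates, of modulus $\ell^{-1/2}$. Therefore
$$\|SW-WZ\|\le\sqrt{2d/\ell},\qquad \|W^*S-ZW^*\|\le\sqrt{2d/\ell}. \tag{2.2}$$

Put
$$E=WW^*,\qquad \Pi=1\otimes E=\iota\iota^*,\qquad G=g\otimes E+1\otimes(1-E).$$
The norms of $G$ and $G^{-1}$ are bounded independently of $\ell$.

Let $F(z)=\sum_{\nu\ge0}F_\nu z^\nu$ have $r\times r$ matrix coefficients with $\sum\|F_\nu\|<\infty$. Write
$$F(S)=\sum_\nu F_\nu\otimes S^\nu,\qquad \|F\|_\infty=\max_{|z|=1}\|F(z)\|.$$
The map $F\mapsto F(S)$ is a unital algebra homomorphism. Also $\|F(S)\|\le\|F\|_\infty$, because $F(S)$ is a compression of multiplication by $F$ on $L^2(\mathbb T;V)$.

**Lemma 2.2.** *Keep $r,d,g,F$ fixed and let $\ell\to\infty$. Then, in operator norm,*
$$GF(S)G^{-1}=\iota\Big(\bigoplus_{a=0}^{d-1}gF(\lambda_a)g^{-1}\Big)\iota^*+(1-\Pi)F(S)(1-\Pi)+o(1). \tag{2.3}$$

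*Proof.* By (2.2), for each $\nu$ the norms of $S^\nu W-WZ^\nu$ and $W^*S^\nu-Z^\nu W^*$ tend to $0$. They are at most $2$. Put $F(Z)=\sum F_\nu\otimes Z^\nu=\bigoplus_aF(\lambda_a)$. Dominated convergence gives
$$F(S)\iota=\iota F(Z)+o(1),\qquad \iota^*F(S)=F(Z)\iota^*+o(1).$$
Hence
$$F(S)=\iota F(Z)\iota^*+(1-\Pi)F(S)(1-\Pi)+o(1).$$
Now conjugate by $G$. It satisfies $G\iota=\iota(g\otimes1)$, commutes with $\Pi$, and is the identity on the range of $1-\Pi$. ∎

The two main terms in (2.3) act on orthogonal subspaces, so the norm of their sum is the larger of their norms. The second term does not involve $g$. This is what allows $g$ to be very badly conditioned.

Call a matrix polynomial $M(z)=\sum M_\nu z^\nu$ *chained* if $M_0$ is a nonzero scalar times $S_r$ and $\langle M_1e_{r-1},e_0\rangle\ne0$.

**Lemma 2.3.** *Let $t$ be a Jordan operator on $V$. Let $M$ be chained, with*
$$\|M\|_\infty<\eta,\qquad \|gM(\lambda_a)g^{-1}-t\|<\eta\quad(0\le a<d). \tag{2.4}$$
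*For all sufficiently large odd $\ell$, the operator $t'=GM(S)G^{-1}$, together with $W$ and a suitable polynomial $p$, is a $(d,\eta)$-refinement of $t$.*

*Proof.* We first show that $t'$ is Jordan. For $\nu\ge1$, the term $M_\nu\otimes S^\nu$ raises the index $s+rj$ by at least $r\nu-(r-1)\ge1$. It raises it by exactly $1$ only when $\nu=1$ and $e_{r-1}\otimes e_j$ is sent to $e_0\otimes e_{j+1}$. The term $M_0\otimes1$ supplies the other subdiagonal entries. So $M(S)$ is strictly lower triangular with nonzero subdiagonal entries, and $t'$ is Jordan.

The operator $1\otimes S$ commutes with $M(S)$, so it equals $p(M(S))$ for a polynomial $p$. It is nilpotent, so $p(0)=0$. Thus $p(t')=G(1\otimes S)G^{-1}$. For large $\ell$, formula (2.3) with $F(z)=z1_V$ gives (R2). Formula (2.3) with $F=M$, together with (2.4), gives (R1).

For (R3), suppose $0\le k\le1$ and $(1-k)t'k=0$. We may assume $k\ne0$. Put $L=\operatorname{ran}k$. Then
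$$t'L\subset\ker(1-k)\subset L.$$
So $L$ is invariant under $t'$, and $L=G\mathcal T_s$ for some $0\le s<rN$. Moreover $k=1$ on $t'L=G\mathcal T_{s+1}$, and $k=0$ on $L^\perp$.

Consider the mutually orthogonal blocks
$$\mathcal B_a=V\otimes\operatorname{span}\{e_j:a\ell\le j<(a+1)\ell\}\qquad(0\le a<d).$$
Each is spanned by consecutive basis vectors of $\mathbb C^{rN}$, and $G$ maps each onto itself. Let $\mathcal B_c$ be the block containing $e_s$. For $a>c$ we have $\mathcal B_a\subset G\mathcal T_{s+1}$, so $k=1$ on $\mathcal B_a$. For $a<c$ we have $\mathcal B_a\perp L$, so $k=0$ on $\mathcal B_a$. Being self-adjoint, $k$ also leaves $\mathcal B_c$ invariant.

For a unit vector $v\in V$, the vector $v\otimes w$ has a component of squared norm $1/d$ in every block. Therefore
$$\frac{d-1-c}{d}\le\langle k(v\otimes w),v\otimes w\rangle\le\frac{d-c}{d}.$$
Since $c$ does not depend on $v$, this proves (R3). ∎

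## 3. Towers of refinements

### 3.1. The order of choices

Put $d_n=2^n$. Start with $t_0=0$ on $V_0=\mathbb C$ and any $\alpha_0\in(0,1]$. A *fast tower* is built by making three choices at each stage $n\ge1$, in this order.

**First,** choose $\eta_n>0$ with
$$8d_n\eta_n\le2^{-n}\min(\alpha_0,\dots,\alpha_{n-1}). \tag{3.1}$$

**Second,** choose any $(d_n,\eta_n)$-refinement $(W_n,t_n,p_n)$ of $t_{n-1}$. It acts on $V_n=V_{n-1}\otimes\mathbb C^{N_n}=\mathbb C^{r_n}$. Write $\iota_n$, $w_n$ and $\operatorname{osc}_n$ for the associated objects.

**Third,** choose any $\alpha_n>0$ small enough that the following hold.

- **(a)** If $0\le k\le1$ on $V_n$ and $\|(1-k)t_nk\|\le3\alpha_n$, then $\operatorname{osc}_n(k)\le2/d_n$.
- **(b)** If $X,Y$ are Hilbert space contractions with $\|X-Y\|\le\alpha_n$, then $\|p_n(X)-p_n(Y)\|\le\eta_n$.
- **(c)** $r_n\alpha_n\le2^{-nr_n}$.

Condition (a) holds for small $\alpha_n$ by (R3) and the compactness of the set of positive contractions on $V_n$. Condition (b) holds for small $\alpha_n$ because $\|X^j-Y^j\|\le j\|X-Y\|$.

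By (3.1),
$$\sum_{m>n}8d_m\eta_m\le\alpha_n\qquad(n\ge0). \tag{3.2}$$
By (R1), $\|t_n\|\le\eta_1+\dots+\eta_n\le\alpha_0\le1$.

### 3.2. The limit operator

Let
$$\Omega_n=\prod_{m>n}\{0,\dots,d_m-1\},$$
with the product of the uniform probability measures, and with coordinates $\omega_m$. Identify $\mathbb C^{d_n}$ with $L^2$ of the $n$-th factor by sending $e_a$ to $\sqrt{d_n}\,\mathbf 1_{\{a\}}$. Put
$$H_n=V_n\otimes L^2(\Omega_n)=L^2(\Omega_n;V_n).$$
Since $H_{n-1}=V_{n-1}\otimes\mathbb C^{d_n}\otimes L^2(\Omega_n)$, the isometry $\iota_n\otimes1$ embeds $H_{n-1}$ in $H_n$. We regard these embeddings as inclusions, and let $H$ be the completion of $\bigcup_nH_n$. It is a separable infinite-dimensional Hilbert space.

Let $\mathcal C_n=V_n\otimes\mathbf 1\subset H_n$ be the space of constant functions. Under our inclusions,
$$v\otimes\mathbf 1_{\Omega_{n-1}}=(v\otimes w_n)\otimes\mathbf 1_{\Omega_n}\qquad(v\in V_{n-1}). \tag{3.3}$$
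So the spaces $\mathcal C_n$ increase. For $m>n$, the space $\mathcal C_m$ contains every function in $H_n$ that depends only on $\omega_{n+1},\dots,\omega_m$. Hence $\bigcup_n\mathcal C_n$ is dense in $H$.

Define $T_n$ to be $t_n\otimes1$ on $H_n$ and $0$ on $H\ominus H_n$. By (R1), $\|T_n-T_{n-1}\|\le\eta_n$. Therefore $T=\lim T_n$ exists in norm, and
$$\|T\|\le\alpha_0,\qquad\|T-T_n\|\le\alpha_n. \tag{3.4}$$

**Proposition 3.1.** *The limit $T$ of any fast tower is quasinilpotent, and its only closed invariant subspaces are $\{0\}$ and $H$.*

*Proof.* Since $T_n^{r_n}=0$, condition (c) gives $\|T^{r_n}\|\le r_n\alpha_n\le2^{-nr_n}$. So the spectral radius of $T$ is $0$.

Let $P$ be the orthogonal projection onto a closed invariant subspace, and put $Q=1-P$. Then $Qf(T)P=0$ for every polynomial $f$. Let $k_n$ be the compression of $P$ to $H_n$, so that $0\le k_n\le1$.

For $m\ge1$, let $Z_m$ be the unitary operator $1\otimes Z\otimes1$ on
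$$H_{m-1}=V_{m-1}\otimes\mathbb C^{d_m}\otimes L^2(\Omega_m).$$
It satisfies $Z_m^{d_m}=-1$. For each $n<m$ it maps $H_n$ onto itself, and acts there as multiplication by $\exp(\pi i(2\omega_m+1)/d_m)$.

*Step 1: $k_n$ almost commutes with $Z_m$ for $m>n$.*

Since $p_m(0)=0$, the operator $p_m(T_m)$ is $p_m(t_m)\otimes1$ on $H_m$ and $0$ on $H\ominus H_m$. By (R2), (b) and (3.4),
$$\|p_m(T)\|\le1+2\eta_m,\qquad\|p_m(T)x-Z_mx\|\le2\eta_m\|x\|\quad(x\in H_{m-1}).$$
We have $Qp_m(T)=Qp_m(T)Q$. So for a unit vector $x\in H_{m-1}$,
$$\|QZ_mx\|\le\|Qp_m(T)Qx\|+2\eta_m\le\|Qx\|+4\eta_m.$$
Iterating this inequality gives, for $0\le j\le d_m$,
$$\|QZ_m^jx\|\le\|Qx\|+4j\eta_m,\qquad \|Qx\|=\|QZ_m^{d_m}x\|\le\|QZ_m^jx\|+4(d_m-j)\eta_m.$$
Thus $\big|\|QZ_m^jx\|^2-\|Qx\|^2\big|\le8d_m\eta_m$. For $x\in H_n$ we have $\|Qx\|^2=\langle(1-k_n)x,x\rangle$. It follows that, on $H_n$,
$$\|Z_m^{-j}k_nZ_m^j-k_n\|\le8d_m\eta_m\qquad(m>n,\ 0\le j\le d_m). \tag{3.5}$$

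*Step 2: $k_n$ is close to a matrix-valued function.*

Fix $n\ge1$. For $m>n$ and an operator $X$ on $H_n$, put
$$\mathcal E_m(X)=\frac1{d_m}\sum_{j=0}^{d_m-1}Z_m^{-j}XZ_m^j.$$
The maps $\mathcal E_m$ are unital, positive and contractive, and they commute with one another. Since $Z_m^{d_m}$ is scalar, $\mathcal E_m(X)$ commutes with $Z_m$.

Put $k^{(n)}=k_n$ and $k^{(m)}=\mathcal E_{n+1}\cdots\mathcal E_m(k_n)$ for $m>n$. By (3.5),
$$\|k^{(m)}-k^{(m-1)}\|\le\|\mathcal E_m(k_n)-k_n\|\le8d_m\eta_m.$$
By (3.2), the operators $k^{(m)}$ converge in norm to an operator $\hat k$ with
$$0\le\hat k\le1,\qquad\|\hat k-k_n\|\le\alpha_n. \tag{3.6}$$

The operator $\hat k$ commutes with all $Z_m$, $m>n$. Since the numbers $\lambda_a$ are distinct, these unitaries generate the von Neumann algebra $1\otimes L^\infty(\Omega_n)$. The algebra $L^\infty(\Omega_n)$ is maximal abelian on $L^2(\Omega_n)$, so it contains each of the $r_n^2$ matrix entries of $\hat k$. Thus $\hat k$ is multiplication by a measurable matrix function $\hat k(\omega)$, with $0\le\hat k(\omega)\le1$ almost everywhere.

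*Step 3: $P$ is almost scalar on $\mathcal C_{n-1}$.*

From $QTP=0$ and (3.4) we get $\|QT_nP\|\le\alpha_n$. The operator $T_n$ has range in $H_n$ and vanishes on $H\ominus H_n$. So the compression of $QT_nP$ to $H_n$ is exactly $(1-k_n)(t_n\otimes1)k_n$. With (3.6) and $\|t_n\|\le1$, this gives
$$\|(1-\hat k)(t_n\otimes1)\hat k\|\le3\alpha_n.$$
The norm of a multiplication operator is an essential supremum. Hence $\|(1-\hat k(\omega))t_n\hat k(\omega)\|\le3\alpha_n$ almost everywhere. By (a), $\operatorname{osc}_n(\hat k(\omega))\le2/d_n$ almost everywhere.

Integrate over $\Omega_n$, and use (3.3) and (3.6). For all unit vectors $x,y\in\mathcal C_{n-1}$ we obtain
$$|\langle Px,x\rangle-\langle Py,y\rangle|\le\frac2{d_n}+2\alpha_n. \tag{3.7}$$

*Step 4: conclusion.*

Any two unit vectors in $\bigcup_j\mathcal C_j$ satisfy (3.7) for all large $n$, and the right side tends to $0$. By density, $\langle Px,x\rangle$ is constant on the unit sphere of $H$. So $P$ is a scalar. Being a projection, it is $0$ or $1$. ∎

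## 4. Proof of Theorem A

Call an operator $\gamma$ on $\mathbb C^r$ *$\Phi$-unitary* if $\gamma^*\Phi_r\gamma=\Phi_r$. These operators form a group. Call $t$ *$\Phi$-Jordan* if $t=\gamma S_r\gamma^{-1}$ for some $\Phi$-unitary $\gamma$. The matrix $\Phi_rS_r$ is Hermitian, so in this case
$$\Phi_rt=(\gamma^{-1})^*\,\Phi_rS_r\,\gamma^{-1}\quad\text{is Hermitian.} \tag{4.1}$$

**Lemma 4.1.** *A weighted shift $e_s\mapsto c_se_{s+1}$ $(0\le s\le r-2)$, $e_{r-1}\mapsto 0$, with positive weights satisfying $c_s=c_{r-2-s}$, is $\Phi$-Jordan.*

*Proof.* The shift equals $\gamma S_r\gamma^{-1}$, where $\gamma=\operatorname{diag}(\gamma_s)$ has positive entries with $\gamma_{s+1}=c_s\gamma_s$. The symmetry of the weights shows that $\gamma_s\gamma_{r-1-s}$ does not depend on $s$. Scale $\gamma$ so that this product is $1$. Then $\gamma^*\Phi_r\gamma=\Phi_r$. ∎

**Lemma 4.2.** *For all $d\ge2$ and $\eta>0$, every $\Phi$-Jordan operator $t$ has a $(d,\eta)$-refinement in which $t'$ is $\Phi$-Jordan and $\Phi_NW=W\Phi_d$.*

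*Proof.* Put $\delta=\eta/2$. Both $t$ and $\delta S_r$ are $\Phi$-Jordan, so $t=g(\delta S_r)g^{-1}$ for some $\Phi$-unitary $g$. Choose $\varepsilon>0$ with $\varepsilon\|g\|\|g^{-1}\|<\eta/2$, and put
$$M(z)=\delta S_r+\varepsilon zR_r.$$
This polynomial is chained and satisfies (2.4). Lemma 2.3 gives a refinement $t'=GM(S)G^{-1}$, and its isometry $W$ satisfies (2.1).

The operator $M(S)$ is a weighted shift on $\mathbb C^{rN}$. Its weight $c_s$ is $\varepsilon$ when $s\equiv-1\pmod r$, and $\delta$ otherwise. The map $s\mapsto rN-2-s$ preserves this congruence, so $M(S)$ is $\Phi$-Jordan by Lemma 4.1.

Finally, $\Phi_{rN}=\Phi_r\otimes\Phi_N$, and $E$ commutes with $\Phi_N$ by (2.1). Therefore
$$G^*\Phi_{rN}G=g^*\Phi_rg\otimes\Phi_NE+\Phi_r\otimes\Phi_N(1-E)=\Phi_{rN}.$$
So $G$ is $\Phi$-unitary, and $t'$ is $\Phi$-Jordan. ∎

*Proof of Theorem A.* The operator $t_0=0=S_1$ is $\Phi$-Jordan. Build a fast tower using Lemma 4.2 at every stage. By Proposition 3.1, its limit $T$ is quasinilpotent and has no nontrivial closed invariant subspace.

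Let $\sigma_n$ be the measure-preserving involution of $\Omega_n$ that replaces every coordinate $\omega_m$ by $d_m-1-\omega_m$. Define a self-adjoint unitary $J_n$ on $H_n$ by
$$(J_nf)(\omega)=\Phi_{r_n}f(\sigma_n\omega).$$
By (2.1), $\Phi_{r_n}\iota_n=\iota_n(\Phi_{r_{n-1}}\otimes\Phi_{d_n})$. Hence $J_n$ extends $J_{n-1}$. The operators $J_n$ therefore define $J=J^*=J^{-1}$ on $H$, and every $H_n$ reduces $J$.

By (4.1), each $JT_n$ is self-adjoint in the Hilbert space sense. So is the norm limit $JT$, which means $JT=T^*J$. On $\mathcal C_n$ the operator $J$ acts as $\Phi_{r_n}$, and $r_n\to\infty$. Thus both eigenspaces of $J$ are infinite-dimensional. ∎

## 5. Proof of Corollary B

Let $H,J,T$ be as in Theorem A.

**Part 1.** The operator $U=e^{iT}$ is invertible and satisfies $U^*JU=J$. Since $U-1$ is quasinilpotent, the logarithmic series expresses $T$ as a norm limit of polynomials in $U$. So $U$ has no nontrivial closed invariant subspace either.

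The closure of an invariant semidefinite subspace is invariant and semidefinite. It cannot be $H$, since the form is indefinite. So it is $\{0\}$.

The polynomials in $T$ form a commutative algebra closed under the Krein space adjoint. The dual pair $(\{0\},\{0\})$ is invariant under this algebra. It has no invariant maximal extension, because maximal nonnegative subspaces are nonzero.

**Part 2.** In $L^2((0,\infty);H)$ define
$$Af=-iJf',\qquad\operatorname{dom}A=\{f\in W^{1,2}((0,\infty);H):f(0)=0\}.$$
This operator is closed, densely defined and symmetric. Its adjoint is given by the same formula on all of $W^{1,2}$, and
$$\operatorname{Im}\langle A^*f,f\rangle=\tfrac12[f(0),f(0)]. \tag{5.1}$$
The deficiency spaces consist of the functions $s\mapsto e^{-s}x$ with $Jx=\pm x$. Both are infinite-dimensional.

Put $(Bf)(s)=Tf(s)$. Then $B$ preserves $\operatorname{dom}A$ and $\operatorname{dom}A^*$. The identity $T^*J=JT$ gives $B^*A\subset AB$ and $B^*A^*\subset A^*B$.

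The graph norm of $A^*$ is the Sobolev norm. The map $f\mapsto f(0)$ is a bounded surjection from $W^{1,2}$ onto $H$, with kernel $\operatorname{dom}A$. So each closed operator $\widetilde A$ between $A$ and $A^*$ has domain $\{f\in W^{1,2}:f(0)\in L\}$ for a closed subspace $L\subset H$. If $B^*\widetilde A\subset\widetilde AB$, then $B$ preserves this domain, so $TL\subset L$. Hence $L=\{0\}$ or $L=H$, that is, $\widetilde A=A$ or $\widetilde A=A^*$.

Finally, let $\widetilde A$ be a dissipative extension of $A$, meaning $\operatorname{Im}\langle\widetilde Af,f\rangle\ge0$ on its domain. This nonnegative form vanishes on $\operatorname{dom}A$, so the Cauchy–Schwarz inequality gives $\widetilde A\subset A^*$. If $\widetilde A$ is maximal dissipative, it is therefore closed. It is not $A$, which has proper self-adjoint extensions. It is not $A^*$, by (5.1). So it cannot satisfy $B^*\widetilde A\subset\widetilde AB$. ∎

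## 6. Proof of Theorem C

We now choose the refinements so that a power of $e^{t'}$ approximates a prescribed function of $t$. The norm of that power must be bounded independently of the stage. The next lemma provides this control.

**Lemma 6.1.** *For every $\rho>0$ there is a polynomial $h$ with $h(0)=0$ and $h(1)=1$, such that $|h|\le1$ and $|\operatorname{Im}h|\le\rho$ on the unit circle.*

*Proof.* Take
$$h(z)=\Big(\sum_{j=1}^K\frac1j\Big)^{-1}\sum_{j=1}^K\frac{z^j}{j}$$
with $K$ large. The sums $\sum_{j\le K}\sin(j\theta)/j$ are bounded uniformly in $K$ and $\theta$, while the harmonic series diverges. ∎

For a polynomial $b$, let $|b|_1$ be the sum of the moduli of its coefficients.

**Lemma 6.2.** *Let $t$ be a Jordan operator on $\mathbb C^r$ with $\|t\|\le1$. Let $b$ be a polynomial, $d\ge2$ and $0<\eta\le1$. There are a $(d,\eta)$-refinement $t'$ of $t$ and an integer $q\ge1$ such that*
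$$\|e^{qt'}\|\le e^{|b|_1+2},\qquad\|e^{qt'}\iota-\iota(e^{b(t)}\otimes1)\|\le\eta. \tag{6.1}$$

*Proof.* Write $\beta=|b|_1$. We make five choices in order.

*(i) A diagonalizable perturbation of $t$.* In a basis in which $t$ is $S_r$, add a small diagonal matrix with distinct entries in $2\pi i\mathbb Q$. This gives an operator $\tilde t=g(i\Theta)g^{-1}$, where $\Theta$ is diagonal with entries in $2\pi\mathbb Q$. We may arrange that
$$\|\Theta\|<\eta,\qquad\|\tilde t-t\|<\eta,\qquad\|e^{b(\tilde t)}-e^{b(t)}\|<\eta.$$

*(ii) The exponent.* There are arbitrarily large integers $q$ with $e^{iq\Theta}=1$. Choose one so large that the diagonal matrix
$$D=i\Theta+\frac1q\,b(i\Theta)$$
satisfies $\|D\|<\eta$ and $\|gDg^{-1}-t\|<\eta$. Then $ge^{qD}g^{-1}=e^{b(\tilde t)}$.

*(iii) The matrix polynomial.* Take $h$ from Lemma 6.1 with $\rho=1/q$, and put
$$\widetilde M(z)=h(-z^d)\,D.$$
Then $\widetilde M(0)=0$ and $\|\widetilde M\|_\infty<\eta$. Since $\lambda_a^d=-1$, we have $\widetilde M(\lambda_a)=D$ for every $a$.

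For $|z|=1$, the matrix $q\widetilde M(z)$ is diagonal, with entries of the form $h(-z^d)(iq\theta+b(i\theta))$, where $\theta$ is real and $|\theta|\le1$. The real part of such an entry is at most
$$q|\theta|\,|\operatorname{Im}h(-z^d)|+|b(i\theta)|\le1+\beta.$$
Hence $\|e^{q\widetilde M}\|_\infty\le e^{\beta+1}$.

*(iv) Making it chained.* Put $M(z)=\widetilde M(z)+\varepsilon(S_r+zR_r)$ with $\varepsilon>0$. Since $d\ge2$, the polynomial $\widetilde M$ has no constant or linear term, so $M$ is chained. For small $\varepsilon$, continuity gives (2.4), and also
$$\|e^{qM}\|_\infty<e^{\beta+2},\qquad\|ge^{qM(\lambda_a)}g^{-1}-e^{b(t)}\|<\eta\quad(0\le a<d). \tag{6.2}$$

*(v) The length $\ell$.* For large odd $\ell$, Lemma 2.3 shows that $t'=GM(S)G^{-1}$ is a refinement. Apply Lemma 2.2 to the entire function $F=e^{qM}$:
$$e^{qt'}=\iota\Big(\bigoplus_a ge^{qM(\lambda_a)}g^{-1}\Big)\iota^*+(1-\Pi)F(S)(1-\Pi)+o(1).$$
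By (6.2) and $\|t\|\le1$, the first term has norm at most $e^\beta+1<e^{\beta+2}$. The second has norm at most $\|F\|_\infty<e^{\beta+2}$, and it vanishes on the range of $\iota$. The two terms act on orthogonal subspaces. So both inequalities in (6.1) hold for large $\ell$. ∎

*Proof of Theorem C.* Let $b_1,b_2,\dots$ list the polynomials with coefficients in $\mathbb Q+i\mathbb Q$, each one infinitely often. Fix $\alpha_0\in(0,1]$ as small as desired, and build a fast tower as follows.

At stage $n$, obtain $t_n$ and an integer $q_n$ from Lemma 6.2, applied to $t_{n-1},b_n,d_n,\eta_n$. Then choose $\alpha_n$ small enough for (a), (b), (c), and also for the condition
$$\|e^{q_nX}-e^{q_nY}\|\le2^{-n}\quad\text{for all contractions }X,Y\text{ with }\|X-Y\|\le\alpha_n.$$
Let $T$ be the limit. By Proposition 3.1 it is quasinilpotent and has no nontrivial closed invariant subspace. By (3.4), $\|T\|\le\alpha_0$.

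The operator $e^{q_nT_n}$ is $e^{q_nt_n}\otimes1$ on $H_n$ and the identity on $H\ominus H_n$. So (6.1) gives
$$\|e^{q_nT}\|\le e^{|b_n|_1+2}+1, \tag{6.3}$$
$$\|e^{q_nT}x-e^{b_n(T_{n-1})}x\|\le(\eta_n+2^{-n})\|x\|\qquad(x\in H_{n-1}). \tag{6.4}$$

Fix a polynomial $b$ in the list, and let $n\to\infty$ through the indices with $b_n=b$. By (6.3), the operators $e^{q_nT}$ are uniformly bounded along these indices. By (6.4) and $T_{n-1}\to T$, they converge to $e^{b(T)}$ on the dense subspace $\bigcup_jH_j$. Hence
$$e^{q_nT}x\longrightarrow e^{b(T)}x\qquad\text{for every }x\in H. \tag{6.5}$$

Now let $x\ne0$, and let $\mathcal O$ be the closure of $\{e^{qT}x:q\ge1\}$. By (6.5) and continuity in the coefficients, $\mathcal O$ contains $e^{b(T)}x$ for every complex polynomial $b$.

Let $f$ be a polynomial with $f(0)\ne0$. It has a holomorphic logarithm near $0$. Since $T$ is quasinilpotent, the Taylor series of this logarithm converges in norm at $T$. So $f(T)$ is a norm limit of operators $e^{b(T)}$ with $b$ a polynomial, and $f(T)x\in\mathcal O$. Perturbing the constant term shows that the same holds when $f(0)=0$.

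Thus $\mathcal O$ contains the closure of $\{f(T)x:f\text{ a polynomial}\}$. This is a nonzero closed $T$-invariant subspace, so it equals $H$. ∎

## References

[Ba] C. Badea, *Quasinilpotent and quasidiagonal operators without invariant subspaces on real and complex Hilbert spaces*, arXiv:2612.11974 (2026).

[Cl] Claude (Anthropic), *A counterexample to the invariant subspace problem on $\ell^2$*, preprint, Hexagon 2612.00240v1 (2026).

[Cv] *Invariant convex sets for operators without non-trivial invariant subspaces*, arXiv:2612.15738 (2026).

[En] P. Enflo, *On the invariant subspace problem for Banach spaces*, Acta Math. 158 (1987), 213–313.

[GR] S. Grivaux and M. Roginskaya, *On Read's type operators on Hilbert spaces*, Int. Math. Res. Not. (2008).

[Kr] M. G. Krein, *A new application of the fixed-point principle in the theory of operators in a space with indefinite metric*, Dokl. Akad. Nauk SSSR 154 (1964), 1023–1026.

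[L1] H. Langer, *Eine Verallgemeinerung eines Satzes von L. S. Pontrjagin*, Math. Ann. 152 (1963), 434–436.

[L2] H. Langer, *Invariante Teilräume definisierbarer J-selbstadjungierter Operatoren*, Ann. Acad. Sci. Fenn. Ser. A I 475 (1971).

[La] E. A. Larionov, *Extension of dual subspaces invariant under an algebra*, Mat. Zametki 3 (1968), 253–260.

[Lp] *Quasinilpotent counterexamples to the invariant subspace problem on reflexive $L^p$ spaces*, arXiv:2612.12033 (2026).

[LT] H. Langer and C. Tretter, *Maximal J-semi-definite invariant subspaces of unbounded J-selfadjoint operators in Krein spaces*, J. Math. Anal. Appl. 494 (2021), 124597.

[Ma] K. Masuda, *On the existence of invariant subspaces in spaces with indefinite metric*, Proc. Amer. Math. Soc. 32 (1972), 440–444.

[Na] M. A. Naimark, *On commuting unitary operators in spaces with indefinite metric*, Acta Sci. Math. (Szeged) 24 (1963), 177–189.

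[OA] OpenAI, *Backward intertwiners and a transitive commutant*, preprint, github.com/openai/math (2026).

[Ph] R. S. Phillips, *The extension of dual subspaces invariant under an algebra*, Proc. Internat. Sympos. Linear Spaces (Jerusalem, 1960), 366–398.

[Po] L. S. Pontryagin, *Hermitian operators in spaces with indefinite metric*, Izv. Akad. Nauk SSSR Ser. Mat. 8 (1944), 243–280.

[Py] S. G. Pyatkov, *On the existence of maximal semidefinite invariant subspaces for J-dissipative operators*, Sb. Math. 203 (2012), 234–256.

[R1] C. J. Read, *A solution to the invariant subspace problem*, Bull. London Math. Soc. 16 (1984), 337–401.

[R2] C. J. Read, *The invariant subspace problem for a class of Banach spaces, 2: hypercyclic operators*, Israel J. Math. 63 (1988), 1–40.

[TT] Zs. Tarcsay and T. Titkos, *Operators on anti-dual pairs: Generalized Krein–von Neumann extension*, arXiv:1810.02619 (2018).
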